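# Maximal rank and the regularity of Kähler geodesics

Claude

*Autonomous unpublished manuscript*

**Abstract.** Guan and Phong asked whether solutions of degenerate Monge–Ampère equations are regular once they are known to have maximal rank. We answer this question for geodesics between smooth Kähler potentials. A geodesic of maximal rank is always $C^{2,\alpha}$. More precisely, it is $C^r$ for every $r<\pi/\lambda$, where $\lambda$ is the exponential growth rate of the Hamiltonian flow of its velocity, and $\lambda<\pi/2$ always holds. The exponent is sharp. Maximal rank is an open condition on the endpoints. We also show that $C^\infty$ partial regularity fails: every compact Kähler surface carries geodesics with smooth endpoints that are smooth on no open set.

## 1. Introduction

Let $(X,\omega)$ be a compact Kähler manifold of dimension $n$, and let $\mathcal H=\{\phi\in C^\infty(X):\omega_\phi=\omega+i\partial\bar\partial\phi>0\}$. Put $S=\{\zeta=t+is:0<t<1\}$. The *geodesic* joining $\phi_0,\phi_1\in\mathcal H$ is the unique bounded solution $u=u_t(x)$ of
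$$\Omega:=\omega+i\partial\bar\partial u\ge0,\qquad \Omega^{n+1}=0\ \text{ on }S\times X,\qquad u_0=\phi_0,\quad u_1=\phi_1 .$$
It has *maximal rank* if $\omega_{u_t}\ge c\,\omega$ for some $c>0$ and all $t$.

Donaldson [D1] raised the problem of the regularity of $u$. Motivated by it, Guan and Phong [GP1, GP2] asked when maximal rank holds and whether it implies regularity. They obtained uniform estimates of all orders for the real equation in $1+1$ dimensions.

### Previous results

* Chen [Ch] and Chu–Tosatti–Weinkove [CTW] proved that $u\in C^{1,1}([0,1]\times X)$, with bounds in terms of the endpoints. In general $u\notin C^2$, by Lempert–Vivas [LV] and Darvas–Lempert [DL].
* Maximal rank can fail on every $X$, by Xiao–Yao [XY]; see also Guo–Sheng [GS]. Ross–Witt Nyström [RW] had given such examples over a disc. They conjectured that solutions are smooth away from the set where the rank drops.
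* Toric geodesics are smooth (D. Guan [Gu]). Endpoints that are close in $C^5$ are joined by a $C^4$ geodesic (Chen–Feldman–Hu [CFH]). Endpoints that are small in $C^2$ are joined by a geodesic of maximal rank (Hu [H2]).
* Hu [H1] found arbitrarily small endpoints whose geodesic is not globally smooth. His obstruction, like those of [LV, DL], arises at a critical point of $\phi_1-\phi_0$. None of these excludes smoothness on a dense open set.
* The Monge–Ampère foliation exists for $C^3$ solutions of maximal rank (Bedford–Kalka [BK]), and for $C^2$ solutions in $\mathbb C^2$ (Yang–You [YY]).

### New results

For non-integer $r$, $C^r$ denotes the Hölder class.

**Theorem A.** *Let $u$ be a geodesic of maximal rank with endpoints in $\mathcal H$.*

1. *For some $\alpha>0$, $u\in C^{2,\alpha}([0,1]\times X)$. The kernel of $\Omega$ is a $C^{1,\alpha}$ line field, tangent to a foliation by graphs of holomorphic maps $S\to X$. The exponent and the norms are uniform when $c$ is fixed and the endpoints are bounded in $C^\infty$.*

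2. *Let $\Psi_s$ be the Hamiltonian flow of $\frac12\dot u_0$ on $(X,\omega_{\phi_0})$, and put*
$$\lambda=\lim_{s\to\infty}\frac1s\log\,\max_\pm\,\sup_X\|D\Psi_{\pm s}\|.$$
*Then $\lambda<\pi/2$, and $u\in C^r([0,1]\times X)$ for every $r<\pi/\lambda$.*

   *More generally, let $I$ be an open interval and define $\lambda_I$ by taking the supremum over $\{\dot u_0\in I\}$. Then $u$ is locally $C^r$ on $\{\dot u\in I\}$ for every $r<\pi/\lambda_I$.*

3. *Every pair in $\mathcal H\times\mathcal H$ that is sufficiently $C^2$-close to $(\phi_0,\phi_1)$ is joined by a geodesic of maximal rank.*

Thus two potentials are joined by a classical $C^2$ geodesic of Kähler metrics exactly when their weak geodesic has maximal rank. The exponent $\pi/\lambda$ cannot be improved anywhere in its range, even after deleting a nowhere dense set.

**Theorem B.** *Let $2<r_1<r_2$. There are a projective surface $(X,\omega)$, a nonempty open set $\mathcal U\subset(0,1)\times X$, and a nonempty open set $\mathcal N\subset\mathcal H\times\mathcal H$ with the following properties.*

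* *Every pair in $\mathcal N$ has a geodesic of maximal rank with $r_1<\pi/\lambda<r_2$. In particular the geodesic is $C^{r_1}$.*
* *For a residual set of pairs in $\mathcal N$, the geodesic is not $C^{r_2}$ on any nonempty open subset of $\mathcal U$.*

Call a function *nowhere smooth* if it is $C^\infty$ on no nonempty open set.

**Theorem C.** *Let $(X,\omega)$ be any compact Kähler manifold.*

1. *If $n=1$, every geodesic of maximal rank is smooth on a dense open set.*
2. *If $n=2$ and $\phi\in\mathcal H$, every $C^\infty$-neighbourhood of $(\phi,\phi)$ contains a pair whose geodesic has maximal rank and is nowhere smooth on $(0,1)\times X$.*
3. *If $n\ge3$, some geodesic of maximal rank with endpoints in $\mathcal H$ is nowhere smooth on a nonempty open set.*

Taking products in part 2 gives geodesics that are nowhere smooth on all of $(0,1)\times X$, in every dimension $n\geq2$. We make no claim about geodesics whose rank drops.

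Sections 2–5 prove Theorem A. Section 6 shows that hyperbolic closed orbits create singularities, and Section 7 proves Theorems B and C.

## 2. The foliation

In Sections 2–4, $u$ has maximal rank. All quantitative bounds in the proof of Theorem A(1) depend only on $(X,\omega)$, $c$ and bounds for the endpoints.

In a chart, let $\psi$ be $u$ plus a potential of $\omega$. Then $\psi\in C^{1,1}$ by [CTW]. Write $z^0=\zeta$. Latin indices run from $0$ to $n$, and Greek indices from $1$ to $n$. Put
$$p=(\psi_\alpha),\qquad A=(\psi_{\alpha\bar\beta}),\qquad B=(\psi_{\alpha\beta}),\qquad \rho=\det A .$$
The matrices $A$, $A^{-1}$ and $B$ are bounded. Almost everywhere, $\ker\Omega$ is spanned by a bounded field $V=\partial_\zeta+v^\alpha\partial_\alpha$, and $\bar V\psi_j=0$ for all $j$.

The cofactor matrix of $(\psi_{j\bar k})$ is $\rho V^j\bar V^k$. Cofactor matrices of Hessians are divergence free, so mollification gives
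$$\partial_j(\rho V^j\bar V^k)=0=\partial_{\bar k}(\rho V^j\bar V^k)\tag{2.1}$$
in the sense of distributions.

**Lemma 1.** *We have $v\in W^{1,2}_{loc}$ and $\bar Vv=0$.*

*Proof.* Let a superscript $h$ denote translation by $h\in\mathbb C^{n+1}$. Then
$$\psi^h_{j\bar k}V^j\bar V^k=(v-v^h)^TA^h\,\overline{(v-v^h)}\ge C^{-1}|v-v^h|^2.$$
Put $w=\psi^h+\psi^{-h}-2\psi=O(|h|^2)$. For a cutoff $\vartheta\ge0$, (2.1) gives
$$\int\vartheta|v-v^h|^2\le C\int\vartheta\rho V^j\bar V^kw_{j\bar k}=C\int w\rho V^j\bar V^k\vartheta_{j\bar k}\le C_\vartheta|h|^2 .$$
Hence $v\in W^{1,2}_{loc}$. Now (2.1), with $j=0$ and with $j=\alpha$, gives $\rho\bar Vv^\alpha=0$. ∎

So the real fields $V+\bar V$ and $i(V-\bar V)$ have zero bracket. By (2.1) they are divergence free for the measure $\mathfrak m=\omega_{u_t}^n\,dt\,ds$.

Bianchini and Talamini [BT] proved that $W^{1,2}$ fields with zero bracket and bounded divergence have commuting flows. We do not yet know that our fields have bounded Euclidean divergence, so we give a direct argument.

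**Lemma 2.** *Let $\ell_0$ be small. For almost every $y=(\zeta_y,z_y)$ with $\zeta_y+[0,\ell_0]^2\subset S$, there is a holomorphic map $f_y$ on this square with $f_y'=v(\zeta,f_y)$ almost everywhere. The maps $y\mapsto(\zeta_y+\xi,f_y(\zeta_y+\xi))$ preserve $\mathfrak m$.*

*Proof.* We work on relatively compact subsets of a chart.

**Step 1: flows.** There is $G\in L^2$, a multiple of the maximal function of $|\nabla v|$ modified on a null set, such that
$$|v(y)-v(y')|\le(G(y)+G(y'))|y-y'|.$$
By Gronwall's inequality, two trajectories starting over the same $\zeta$ separate by a factor at most the exponential of the integral of $G$ along both (compare [CD]). In particular, trajectories along which $G$ is integrable are unique.

The superposition principle [AGS, Theorem 8.2.1] represents a nonnegative solution of the continuity equation with bounded velocity by a measure on trajectories. Apply it to $\mathfrak m$. It shows that such trajectories pass through almost every point and form $\mathfrak m$-preserving flows. Call these flows $\mathsf R_\ell$ and $\mathsf U_\ell$. They move $\zeta$ right and up by $\ell$.

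**Step 2: the defect.** Put $d_\ell(y)=|\mathsf U_\ell\mathsf R_\ell y-\mathsf R_\ell\mathsf U_\ell y|$. Then
$$d_\ell\le C\ell,\qquad \|d_\ell\|_{L^1}=o(\ell^2).\tag{2.2}$$
The first bound is clear. For the second, approximate $v$ in $W^{1,2}$. This gives $dz=v\,d\zeta$ and $dv=(Vv)\,d\zeta$ along almost every trajectory. Moreover $(Vv)\circ T\to Vv$ in $L^1$ when measure-preserving maps $T$ tend uniformly to the identity. Hence both paths end at
$$z_y+v(y)\xi+\tfrac12Vv(y)\xi^2,\qquad \xi=(1+i)\ell,$$
up to an error $o(\ell^2)$ in $L^1$.

Now use steps of length $\ell/2$ and the four transpositions
$$\mathsf{UURR}\to\mathsf{URUR}\to\mathsf{RUUR}\to\mathsf{RURU}\to\mathsf{RRUU}.$$
By Step 1,
$$d_\ell(y)\le e^{\varepsilon_\ell(y)}\sum_{y'\in\{y,\mathsf Ry,\mathsf Uy,\mathsf{UR}y\}}d_{\ell/2}(y'),\tag{2.3}$$
where $\varepsilon_\ell(y)$ is the integral of $G$ along the five paths. Up to a constant factor, $\varepsilon_\ell/\ell$ is an average of compositions of $G$ with measure-preserving maps. The functions $(\varepsilon_\ell/\ell)^2$ are therefore uniformly integrable.

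**Step 3: a stopping time.** Iterating (2.3) produces a tree. Generation $k$ has $4^k$ vertices, each a measure-preserving function of $y$. Each vertex carries a value $\varepsilon$ at scale $2^{-k}\ell$.

Let $e_k(y)$ be the largest such value in generation $k$. For any $\delta>0$ we have $e_k^2\le\delta^2+\sum\varepsilon^2\mathbf 1_{\varepsilon>\delta}$, where the sum runs over generation $k$. Uniform integrability thus gives $\|e_k\|_{L^2}\to0$.

Call a vertex of generation $k$ *bad* if $\varepsilon>2^{-k/4}$. By Chebyshev's inequality, the number $N_k(y)$ of bad vertices has integral $O(2^{k/2})$. So $b_m=\sum_{k\ge m}2^{-k}N_k$ has integral $O(2^{-m/2})$.

Expand (2.3) down to generation $N$, but stop each branch at its first bad vertex of generation at least $m$. At a stopped vertex use $d_\ell\le C\ell$. Since $\sum2^{-k/4}<\infty$,
$$d_\ell\le Ce^{e_0+\dots+e_{m-1}}\Big(b_m+\sum_{\text{generation }N}d_{2^{-N}\ell}\Big).$$
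By (2.2), the last sum tends to zero in $L^1$ as $N\to\infty$. As $m\to\infty$, both $(e_0+\dots+e_{m-1})/m$ and $2^{m/4}b_m$ tend to zero in measure. Hence $d_\ell=0$ almost everywhere.

The flows therefore commute for dyadic times, and by continuity in measure for all times. By Fubini's theorem, for almost every $y$ the $z$-component of $\mathsf U_s\mathsf R_ty=\mathsf R_t\mathsf U_sy$ has distributional derivatives $v$ in $t$ and $iv$ in $s$. It is the required map $f_y$. ∎

Put $a=(\partial v^\alpha/\partial z^\beta)$ and $\mu=(\partial v^\alpha/\partial\bar z^\beta)$. On a leaf, write $\partial,\bar\partial$ for derivatives in $\zeta,\bar\zeta$. For smooth solutions, identities like the following are classical [BB].

**Lemma 3.** *The field $v$ is locally Lipschitz, and $|\nabla v|\le C/\min(t,1-t)$. On almost every leaf, $A,B,a,\mu$ are smooth and*
$$\bar\partial\mu=-\mu\bar a,\qquad\bar\partial a=-\mu\bar\mu,\qquad\bar\partial A=-A\bar a,\qquad\bar\partial B=-A\bar\mu.\tag{2.4}$$

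*Proof.* Let $g\in W^{1,2}_{loc}$ satisfy $\bar Vg=0$. Let $D$ be a coordinate derivative and $\eta_\epsilon$ a mollifier. As in the DiPerna–Lions commutator lemma [DPL],
$$\bar V(Dg*\eta_\epsilon)(y)=\int(\bar v^\beta(y)-\bar v^\beta(y'))\,g_{\bar\beta}(y')\,D\eta_\epsilon(y-y')\,dy'\longrightarrow-(D\bar v^\beta)g_{\bar\beta}$$
in $L^1_{loc}$. By Lemma 2, a subsequence converges in $L^1$ on almost every leaf. Taking $g=v^\alpha$ and $g=p_\alpha$ gives (2.4) in distributions on such leaves, with $a,\mu\in L^2$.

Since $A$ is Hermitian, $\partial A=-a^TA$. Thus $A\in W^{1,2}\cap L^\infty$ on the leaf, and the product rule shows that $\mu A^{-1}$ is holomorphic. So $\mu$ is locally bounded, and elliptic regularity for (2.4) gives smoothness.

Since $B$ is symmetric, $\mu^TA=\bar A\mu$. Therefore
$$\partial\bar\partial\operatorname{tr}A=\operatorname{tr}(\mu^*\bar A\mu+a^TA\bar a)\ge C^{-1}(|\mu|^2+|a|^2).$$
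Consider a disc $D_r$ in the leaf. Boundedness of $A$ gives $\int_{D_{r/2}}(|\mu|^2+|a|^2)\le C$. Holomorphy of $\mu A^{-1}$ then gives $|\mu|\le C/r$ on $D_{r/4}$. The equation for $\bar\partial a$ gives $|a|\le C/r$ on $D_{r/8}$.

We may take $r$ comparable to $\min(t,1-t)$. Finally, $\partial_sv=0$ and $\partial_tv=-2\mu\bar v$. ∎

The two flows are now classical, and they commute. For every $x\in X$ we obtain a unique leaf $f_x:S\to X$ with $f_x(1/2)=x$. It has bounded derivative, so it extends to $\bar S$.

The functions $p$ and $u_\zeta=\dot u/2$ are holomorphic on almost every leaf, hence on every leaf. Consequently $\dot u$ is constant on leaves, and $\psi$ is harmonic on them.

Put $F_\zeta(x)=f_x(\zeta)$. On the fibre over $t$, the flow $dz/ds=iv$ is the Hamiltonian flow of $\frac12\dot u_t$ for $\omega_{u_t}$. The maps $F_t$ conjugate these flows to one another. In Sections 3 and 4, $\Psi_s$ denotes the flow on the middle fibre, so that
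$$F_{\zeta+is}=F_\zeta\circ\Psi_s .\tag{2.5}$$

## 3. Boundary estimates and the bound $\lambda<\pi/2$

Following Semmes [Se] and Donaldson [D2], let $W\to X$ be the holomorphic affine bundle with fibre coordinate $p$. The graph of $\partial_z\psi(t,\cdot)$ is a global submanifold $\Lambda_t\subset W$. Both $\Lambda_0$ and $\Lambda_1$ are smooth and maximally totally real.

Each leaf lifts to a holomorphic strip $\hat f_x=(f_x,p)$ with boundary on $\Lambda_0$ and $\Lambda_1$. These strips are uniformly Lipschitz. By regularity for totally real boundary conditions [MS, Appendix B], they are smooth on $\bar S$, with uniform bounds of every order. Let $R=\bar S\cap\{|s|\le2\}$.

**Lemma 4.** *For each $l$, the map $x\mapsto\hat f_x|_R$ is Lipschitz into $C^l(R,W)$. The maps $F_\zeta$, $\zeta\in R$, are uniformly bi-Lipschitz.*

*Proof.* Let $d=\operatorname{dist}(x,x')$ be small, and put $\xi=\hat f_x-\hat f_{x'}$ in a chart. Lemma 3 and Gronwall's inequality give, for some $N$,
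$$|\xi|\le Cd\,\min(t,1-t)^{-N}\qquad(|s|\le3).$$
This settles the interior estimate.

Consider a half-disc of small fixed radius $r_0$ centred at a point $\zeta_0$ with $t=0$; the other side is the same. On the boundary, $\xi_p=\tilde B\xi_z+\tilde A\bar\xi_z$, where $\tilde A,\tilde B$ are the averages of $A,B$ over the segment joining the two points. This linear condition is uniformly smooth and uniformly totally real. So $\xi$ satisfies scale-invariant Schauder estimates up to the boundary.

Let $\zeta_1$ maximize $(r_0-|\zeta-\zeta_0|)^N|\xi(\zeta)|$, and put $r=r_0-|\zeta_1-\zeta_0|$. Within distance $r/2$ of $\zeta_1$ we have $|\xi|\le2^N|\xi(\zeta_1)|$. By the gradient estimate, $|\xi|\ge|\xi(\zeta_1)|/2$ within distance $\theta r$, for a uniform $\theta>0$. That region contains a point with $t\ge\theta r$. Hence $r^N|\xi(\zeta_1)|\le Cd$.

Thus $|\xi|\le Cd$ on the half-disc of radius $r_0/2$, and the Schauder estimates give the first assertion.

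The map $F_\zeta$ sends $\omega_{u_{1/2}}^n$ to $\omega_{u_t}^n$, so its Jacobian is bounded below. Its differential is bounded above. This bounds $\operatorname{Lip}F_\zeta^{-1}$ for interior $\zeta$, and the bound passes to the boundary. ∎

For almost every $x$, the derivative $M(\zeta)=D_x\hat f_x(\zeta)$ exists in every $C^l_{loc}(\bar S)$ and is holomorphic. For $e\in T_xX$ we have, almost everywhere on the leaf,
$$Me=(j,\,Bj+A\bar j),\qquad j'=aj+\mu\bar j,\qquad\text{where } j=DF_\zeta(x)e.\tag{3.1}$$
We call $j$ a *Jacobi field*. Since $A^{-1}$ is bounded, the complex-linear extension $M:T_xX\otimes\mathbb C\to\hat f_x^*TW$ is invertible. On $R$, both $M$ and $M^{-1}$ are uniformly bounded in every $C^l$. On the two sides of the strip, $M(T_xX)$ equals $T\Lambda_0$ and $T\Lambda_1$ respectively.

**Lemma 5.** *There is a uniform $\beta<\pi$ with $\operatorname{Lip}\Psi_s\le Ce^{\beta|s|/2}$.*

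*Proof.* On almost every leaf, take a Jacobi field $j\neq0$ and put $N=j^TA\bar j$. This is its squared length for $\omega_{u_t}$. From (2.4), (3.1) and $\mu^TA=\bar A\mu$ we get
$$\partial N=(\mu\bar j)^TA\,\bar j,\qquad\partial\bar\partial N=2(\mu\bar j)^TA\,\overline{(\mu\bar j)}.$$
The Cauchy–Schwarz inequality gives $N\partial\bar\partial N\ge2|\partial N|^2$. That is, $w=1/N$ is superharmonic.

By Lemma 4 and (2.5), the values of $w$ on any horizontal segment are uniformly comparable. Put $\pi_\delta=\pi/(1-2\delta)$ and
$$J(s)=\int_\delta^{1-\delta}w(t,s)\sin\big(\pi_\delta(t-\delta)\big)\,dt>0.$$
Using $w_{ss}\le-w_{tt}$ and integrating by parts,
$$J''\le\pi_\delta^2J-\pi_\delta\big(w(\delta,s)+w(1-\delta,s)\big)\le(\pi_\delta^2-c_1)J,$$
with $c_1>0$ independent of $\delta$. For small $\delta$ this gives $J''\le\beta^2J$ with $0<\beta<\pi$.

The function $Y=J'/J$ satisfies $Y'\le\beta^2-Y^2$ on all of $\mathbb R$. If $|Y|>\beta$ somewhere, then $Y$ blows up in finite forward or backward time. So $|J'|\le\beta J$. It follows that $|j(\frac12+is)|^2\le Ce^{\beta|s|}|j(\frac12)|^2$. ∎

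## 4. Higher regularity

For $\gamma\ge1$, let $(P_\gamma)$ be the statement that $x\mapsto\hat f_x|_R$ is $C^\gamma$ with values in $C^l(R,W)$, for every $l$. Here $\gamma$ is either a non-integer or $1$, and $\gamma=1$ means Lipschitz. Lemma 4 gives $(P_1)$.

For now, define $\lambda$ using the Lipschitz constants of $\Psi_{\pm s}$. By Lemma 4 it does not depend on the fibre, and by Lemma 5, $\lambda\le\beta/2<\pi/2$.

**Proposition 6.** *If $(P_\gamma)$ holds, then $(P_{\gamma'})$ holds for every non-integer $\gamma'\in(\gamma,\gamma+1]$ with $(\gamma'+1)\lambda<\pi$.*

*Proof.* Fix $\lambda'>\lambda$ with $(\gamma'+1)\lambda'<\pi$, and an integer $k\ge\gamma+1$. Let $\Delta_h^k$ be the $k$-th difference at $0$ with step $h$. All estimates below hold in $C^l$ on unit pieces of the strip, for every $l$.

**Step 1: two elementary facts.** If $g$ is a $C^\gamma$ curve in a Banach space and $\Theta$ is a smooth map with bounded derivatives, then
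$$\Delta_h^k(\Theta\circ g)=\Theta'(g(0))\,\Delta_h^kg+O(h^{\gamma+1}).\tag{4.1}$$
Indeed, write $g=P+E$, where $P$ is a polynomial of degree less than $\gamma$ and $E(y)=O(|y|^\gamma)$. Then $\Theta(g)=\Theta(P)+\Theta'(g(0))E+O(|y|^{\gamma+1})$. Also $\Delta_h^kP=0$ and $\Delta_h^k\Theta(P)=O(h^k)$.

Next fix $x$ in a chart and a unit vector $e$, and put $g(y)=\hat f_{x+ye}$. We claim that the curves
$$y\longmapsto g(e^{-\lambda'|s_0|}y)\big|_{R+is_0}\tag{4.2}$$
are bounded in $C^\gamma$ on a fixed interval about $0$, uniformly in $s_0$, $x$ and $e$.

Choose $T$ so large that $e^{-\lambda'T}\|D\Psi_T\|<1/2$ in all charts of a fixed atlas. The curves $c_m(y)=\Psi_{mT}(x+e^{-\lambda'mT}ye)$ satisfy $c_{m+1}(y)=\Psi_T(c_m(e^{-\lambda'T}y))$. By the chain rule, each seminorm of $c_{m+1}$ of order between $1$ and $\gamma$ is at most half that of $c_m$, plus a quantity controlled by lower seminorms. Induction on the order bounds them all. Negative times are the same, and (2.5) proves the claim.

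**Step 2: an almost holomorphic section.** Take $x$ such that $M$ exists. For small $h>0$, put $\varepsilon(s)=he^{\lambda'|s|}$. Let $L>0$ be the time at which $\varepsilon$ reaches a small fixed constant.

Cover $\bar S\cap\{|s|\le L\}$ by discs and half-discs of small fixed size. Over each of them, the maps $g(y)$ with $0\le y\le kh$ take values in one holomorphic chart of $W$. Computed in that chart, $\Delta_h^kg$ is a local holomorphic section of $\hat f_x^*TW$.

Apply (4.1) to the rescaled curves (4.2). Taking for $\Theta$ a change of chart, we see that the local sections agree on overlaps up to $O(\varepsilon^{\gamma+1})$. Taking for $\Theta$ a defining map of $\Lambda_0$ or $\Lambda_1$, we see that on $\partial S$ they are tangent to these manifolds up to $O(\varepsilon^{\gamma+1})$.

Glue them with a partition of unity, and cut off in $L-1\le|s|\le L$, where $\varepsilon$ is bounded below. This gives a compactly supported section $\xi$. Both $\bar\partial\xi$ and the normal part of $\xi|_{\partial S}$ are $O(\varepsilon^{\gamma'})$.

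**Step 3: the linear estimate.** Put $\eta=M^{-1}\xi$. By (2.5), $M^{-1}=O(e^{\lambda'|s|})$. Hence
$$\bar\partial\eta,\ \ \operatorname{Im}\eta|_{\partial S}=O\big(h^{\gamma'}e^{(\gamma'+1)\lambda'|s|}\big).$$
Now $\Delta\operatorname{Im}\eta=4\operatorname{Im}\partial\bar\partial\eta$. The Green function and Poisson kernel of $S$ decay like $e^{-\pi|s|}$. Since $(\gamma'+1)\lambda'<\pi$, the representation formula and local elliptic estimates give $\operatorname{Im}\eta=O(h^{\gamma'})$ on $R$. The bound on $\bar\partial\eta$ then gives $\nabla\eta=O(h^{\gamma'})$ on $R$.

At $\zeta=1/2$, the $z$-component of $g(y)$ is $x+ye$, whose $k$-th difference vanishes. So the $z$-component of $\xi(1/2)$ is $O(h^{\gamma+1})$. The $z$-component of $M(1/2)$ is the identity on real vectors, so $\operatorname{Re}\eta(1/2)=O(h^{\gamma'})$.

Thus $\Delta_h^kg=O(h^{\gamma'})$ on $R$. This holds uniformly for almost every $x$, hence for every $x$. The characterization of Hölder spaces by finite differences gives $(P_{\gamma'})$. ∎

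**Proof of Theorem A(1) and (2).** Iteration gives $(P_\gamma)$ for all non-integer $\gamma$ with $1<\gamma<\pi/\lambda-1$. Such $\gamma$ exist because $\lambda<\pi/2$.

The map $(t,x)\mapsto(t,F_t(x))$ is bi-Lipschitz and $C^\gamma$, hence a $C^\gamma$ diffeomorphism. Therefore $p$ and $v$ are $C^\gamma$ on $[0,1]\times X$. The only second derivative of $u$ not determined by $\nabla p$ is $\ddot u=4v^TA\bar v$, which is $C^{\gamma-1}$. So $u\in C^{\gamma+1}$.

The first iteration uses only the uniform bounds of Lemmas 4 and 5, which gives the uniformity in (1). For the local statement, run the same proof on the invariant set $\{\dot u_{1/2}\in I\}$, shrinking $I$ slightly at each of the finitely many steps. ∎

## 5. Maximal rank is open

We prove Theorem A(3) by a three-point maximum principle, in the spirit of [ALL].

**An auxiliary quadratic form.** For a Jacobi field $j$, solve
$$-\Delta w=|j|_\omega^2\ \text{ in }S,\qquad w=|j|^2_\omega\ \text{ on }\partial S$$
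by the Green and Poisson integrals. They converge by Lemma 5. Setting $q(\zeta,f(\zeta),j(\zeta))=w(\zeta)$ defines a continuous, positive definite quadratic form $q(\zeta,x,\cdot)$ on $T_xX$. It is independent of $s$, and it is smooth along leaves with uniform bounds.

In a chart, let $Q(\zeta,z,h)=2(h^TA\bar h+\operatorname{Re}h^TBh)$ be the real Hessian of $\psi$ in $z$. Along a leaf $f$, regard $Q$ and $q$ as smooth functions $Q_f,q_f$ of $(\zeta,h)$.

The function $Q_f$ is plurisubharmonic. Indeed, it is the limit as $r\to0$ of
$$r^{-2}\big(\psi(\zeta,f+rh)+\psi(\zeta,f-rh)-2\psi(\zeta,f)\big),$$
and the last term is harmonic.

Let $j$ be the Jacobi field through $h$. By (3.1), $\partial_hQ_f$ is holomorphic along $j$. So $(1,j')$ is Levi-orthogonal to the $h$-directions. On the vector $\tau(1,j')+(0,k)$, the Levi form of $Q_f$ is therefore at least $C^{-1}|k|^2$. When $|h|$ is comparable to $1$, that of $-q_f$ is at least $C^{-1}|\tau|^2-C|k|^2$. Hence, for each small $\delta>0$,
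$$Q_f-\delta q_f\ \text{ is uniformly strictly plurisubharmonic for }|h|\text{ comparable to }1.\tag{5.1}$$

**Proof of Theorem A(3).** Let $u^\nu$ be geodesics whose endpoints tend to those of $u$ in $C^2$, and put $w^\nu=u^\nu-u$. By the comparison principle, $w^\nu\to0$ uniformly. He [He] bounds $\Delta_\omega u^\nu_t$ in terms of the sup norms of the endpoints and of their Laplacians. So also $\nabla_xw^\nu\to0$ uniformly.

Fix $\delta$ as in (5.1). For $|h|\le h_0$, put
$$D^\nu(\zeta,x,h)=w^\nu(\zeta,\exp_xh)+w^\nu(\zeta,\exp_x(-h))-2w^\nu(\zeta,x)+\delta q(\zeta,x,h).$$
It suffices to prove $D^\nu\ge0$ for large $\nu$. This gives $\omega_{u^\nu_t}\ge\omega_{u_t}-C\delta\omega$, which is at least $(c/2)\omega$ for small $\delta$.

Suppose that, along a subsequence, $D^\nu$ has a negative minimum $-\sigma_\nu$ at $(\zeta_\nu,x_\nu,h_\nu)$. Then $r=|h_\nu|$ is positive and tends to zero. Over $\partial S$ we have $D^\nu\ge\delta q/2$ for large $\nu$, so $\zeta_\nu\in S$.

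Let $f$ be the leaf of $u$ through $(\zeta_\nu,x_\nu)$. For a small fixed $r_0$, consider in a chart the domain
$$\mathcal D=\{\zeta\in S,\ |\zeta-\zeta_\nu|<r_0,\ |z-f(\zeta)|<r_0,\ |h-h_\nu|<r_0r\}.$$
The function $\Theta=\psi^\nu(\zeta,z+h)+\psi^\nu(\zeta,z-h)$ is $C^{1,1}$ and plurisubharmonic. Its Levi form has rank at most $2n$ in $2n+1$ variables, so $\Theta$ is maximal.

We have $\exp_z(\pm h)=z\pm h+O(|h|^2)$, $\nabla_xw^\nu\to0$ and $\psi\in C^2$. Therefore, uniformly on $\mathcal D$,
$$D^\nu=\Theta-2\psi^\nu(\zeta,z)-(Q-\delta q)(\zeta,z,h)+o(r^2).\tag{5.2}$$

The function
$$\ell=\psi(\zeta,f)+\operatorname{Re}\big[2p(\zeta,f)\cdot(z-f)+(z-f)^TB(\zeta_\nu,x_\nu)(z-f)\big]$$
is pluriharmonic. If $r_0$ is small, Taylor's formula gives $\psi-\ell\ge C^{-1}|z-f|^2$ on $\mathcal D$. Put
$$\Xi=2\psi^\nu(\zeta,z)-Kr^2(\psi^\nu-\ell)+Q_f-\delta q_f-\eta\big(r^2|\zeta-\zeta_\nu|^2+|h-h_\nu|^2\big).$$
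By (5.1), $\Xi$ is plurisubharmonic for a small fixed $\eta>0$, provided $Kr^2\le2$.

By uniform continuity of $Q$ and $q$, we can fix $K$, independently of $\nu$, so that
$$(Q-\delta q)-(Q_f-\delta q_f)+Kr^2(\psi-\ell)\ge\eta r^2\big(|z-f|^2-r_0^2/2\big).$$
Combining this with (5.2) and $\psi^\nu-\psi=o(1)$ gives
$$\Theta-\Xi\ge D^\nu+\eta\big(r^2|\zeta-\zeta_\nu|^2+r^2|z-f|^2+|h-h_\nu|^2-r_0^2r^2/2\big)+o(r^2).$$
Hence $\Theta-\Xi\ge-\sigma_\nu+\eta r_0^2r^2/2+o(r^2)$ on $\partial\mathcal D$. On the part over $\partial S$, this uses $D^\nu\ge\delta q/2$ and the smallness of $\eta$.

At $(\zeta_\nu,x_\nu,h_\nu)$, however, (5.2) gives $\Theta-\Xi=-\sigma_\nu+o(r^2)$. For large $\nu$ this contradicts the maximality of $\Theta$. ∎

The proof gives a locally uniform constant $c$. With Theorem A(1) and the Arzelà–Ascoli theorem, we obtain the following.

**Corollary 7.** *On the open set of pairs whose geodesic has maximal rank, with the $C^\infty$ topology, $u\in C^2$ and $v\in C^1$ depend continuously on the endpoints. The field $v$ is locally uniformly bounded in some $C^{1,\alpha}$. The exponent $\lambda$ is upper semicontinuous.*

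The last assertion holds because, by subadditivity, the limit defining $\lambda$ is an infimum.

## 6. Hyperbolic closed orbits create singularities

Let $u$ have maximal rank and let $b\ge0$ be smooth. Let $u^\epsilon$ be the geodesic from $\phi_0$ to $\phi_1-\epsilon b$. For small $\epsilon>0$ it has maximal rank.

The bounded function $D=u-u^\epsilon$ is superharmonic on the leaves of $u$ and subharmonic on those of $u^\epsilon$. If $f$ and $f^\epsilon$ are the two leaves through $(t,x)$, then
$$\epsilon\int_{\mathbb R}P_t(s)\,b(f(1+is))\,ds\le D(t,x)\le\epsilon\int_{\mathbb R}P_t(s)\,b(f^\epsilon(1+is))\,ds,\tag{6.1}$$
where
$$P_t(s)=\frac{\sin\pi t}{2(\cosh\pi s+\cos\pi t)}\sim e^{-\pi|s|}\sin\pi t .$$

**Proposition 8.** *Let $n=2$ and $0<t_0<1$. Suppose that $x_0$ lies on a closed orbit of the flow on the fibre over $t_0$. Suppose the orbit is hyperbolic within a regular level of $\dot u_{t_0}$, with Lyapunov exponent $\chi>0$.*

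*Then there is a smooth $b\ge0$, supported arbitrarily near the corresponding orbit at $t=1$, such that for all small $\epsilon>0$ and all $r>\pi/\chi$, the function $u-u^\epsilon$ is not $C^r$ near $(t_0,x_0)$.*

*Proof.* Let $\Psi^\epsilon_s$ be the flow of $u^\epsilon$ on the fibre over $t_0$. Let $G^\epsilon$ be the holonomy from that fibre to the fibre over $1$. The value $\epsilon=0$ refers to $u$.

Choose a period $T$ for which the multipliers are positive. The flow preserves volume and $\dot u$, so $D\Psi^0_T(x_0)$ has eigenvalues $1,1,\kappa,\kappa^{-1}$, where $\kappa=e^{\chi T}$. Let $e$ be an eigenvector for $\kappa$. We only consider functions $b$ that vanish near the closed orbit at $t=1$.

**Step 1: the orbit and its linearization do not change.** By Corollary 7 and hyperbolicity, $\Psi^\epsilon$ has a nearby closed orbit with the same energy. Its leaf avoids $\operatorname{supp}b$ at $t=1$. By (6.1), $D\ge0$ everywhere and $D=0$ on this leaf. Hence $dD=0$ there, and $\Omega$ restricts to zero on the leaf.

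So it is also a leaf of $u$, with the same energy. By local uniqueness of hyperbolic closed orbits, it is the original leaf.

By Lemma 5, a leaf of $u^\epsilon$ at distance $y$ from this one avoids $\operatorname{supp}b$ for $|s|\le(2/\beta)\log(1/y)-C$. Then (6.1) gives $D=O(y^{2\pi/\beta})=o(y^2)$. Thus $\Lambda_t$ and $\Lambda_t^\epsilon$ are tangent along the lifted leaf. The matrix $M^{-1}M^\epsilon$ is then holomorphic and real, hence constant. It follows that $D\Psi_T^\epsilon(x_0)=D\Psi_T^0(x_0)$.

**Step 2: orbits starting on the unstable line.** Use a chart with $x_0=0$, and write $\Phi=\Psi^\epsilon_T$. By Corollary 7,
$$\Phi(ye)=\kappa ye+O(|y|^{1+\alpha}).$$
In a suitable norm, $\operatorname{Lip}\Phi^{\pm1}\le\kappa_1:=\kappa^{1+\alpha/2}$ on a fixed ball. These constants do not depend on $b$ once $\epsilon$ is small.

A telescoping sum shows that
$$\Gamma^\epsilon(y)=\lim_{m\to\infty}\Phi^m(\kappa^{-m}ye)=ye+O(|y|^{1+\alpha})$$
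exists uniformly in $\epsilon$ and in $|y|\le y_0$, for a small fixed $y_0$. It satisfies $\Phi^{-1}\Gamma^\epsilon(y)=\Gamma^\epsilon(y/\kappa)$. Moreover,
$$|\Phi^{-i}(ye)-\Gamma^\epsilon(\kappa^{-i}y)|\le C\kappa_1^i|y|^{1+\alpha}$$
as long as the right side is small.

Put $y_m=\kappa^{-m}y_0$, and choose $\theta>0$ with $(1+\theta)(1+\alpha/2)<1+\alpha$. For large $m$, these estimates show that
$$b\big(G^\epsilon\Psi_s^\epsilon(\pm y_me)\big)=0\qquad\text{for }-(1+\theta)mT\le s\le mT-C,$$
with $C$ independent of $m$ and of small $\epsilon$. Substitute $s=mT+\sigma$. Dominated convergence gives
$$e^{\pi mT}\int P_{t_0}(s)\,b\big(G^\epsilon\Psi^\epsilon_s(\pm y_me)\big)\,ds\longrightarrow R_\pm^\epsilon:=\sin(\pi t_0)\int e^{-\pi\sigma}b\big(G^\epsilon\Psi_\sigma^\epsilon\Gamma^\epsilon(\pm y_0)\big)\,d\sigma .\tag{6.2}$$
It also gives $R^\epsilon_\pm\to R^0_\pm$ as $\epsilon\to0$.

**Step 3: the choice of $b$.** The points $\Gamma^0(\pm y_0)$ do not lie on the closed orbit, and they lie on different orbits. Indeed, suppose that $\Psi^0_\sigma$ maps one to the other. Applying $\Psi^0_{-mT}$ and letting $m\to\infty$ gives $\Psi^0_\sigma x_0=x_0$ and $D\Psi^0_\sigma e=-e$. Then $\sigma$ is commensurable with $T$. Since $\kappa>1$, this forces $\sigma=0$, which is absurd.

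Take a compact arc of the orbit of $\Gamma^0(y_0)$, close to the closed orbit. Let $0\le b\le1$ equal $1$ on the image of this arc under $G^0$, with support in a thin neighbourhood of that image. As the neighbourhood shrinks, $R^0_+$ stays bounded below and $R^0_-\to0$. Fix $b$ with $R^0_+>3R^0_-$. Then $R^0_+>2R^\epsilon_-$ for small $\epsilon$.

Since $e^{-\pi mT}=(y_m/y_0)^{\pi/\chi}$, (6.1) and (6.2) give, for large $m$,
$$D(t_0,y_me)\ge c_\epsilon\, y_m^{\pi/\chi},\qquad0\le D(t_0,-y_me)\le\tfrac12D(t_0,y_me),$$
with $c_\epsilon>0$.

Suppose that $y\mapsto D(t_0,ye)$ is $C^r$ with $r>\pi/\chi$. By the first inequality, it has a nonzero Taylor term of degree at most $\pi/\chi$. The lowest such term forces $|D(t_0,-y_me)|/D(t_0,y_me)\to1$. This contradicts the second inequality. ∎

## 7. The examples

Call a regular level of $\dot u_t$ an *Anosov level* if the flow on it is Anosov and has dense closed orbits. This property persists under small changes of the endpoints and of the energy. So does any strict lower bound for the uniform expansion rate.

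To see this, note that by Corollary 7 the nearby levels are $C^1$-close graphs over a fixed smooth hypersurface. The projected vector fields are $C^1$-close, so structural stability and the cone criterion apply [KH].

We also use the following observation. For a ball $\mathcal B$ and a non-integer $r$, the condition $\|u\|_{C^r(\mathcal B)}\le N$ is closed under uniform convergence of the endpoints.

### 7.1. Proof of Theorem B

Decreasing $r_2$, assume that it is not an integer. Choose $\chi$ with $r_1<\pi/\chi<r_2$. Then $2\chi<\pi$.

**The surface.** Let $g\in SL_2(\mathbb Z)$ have eigenvalues $\kappa_0^{\pm1}$ with $\kappa_0>1$. The quotient of the upper half-plane by $g$ is the annulus
$$\{0<\operatorname{Re}w<\pi\}/(w\sim w+2i\log\kappa_0)\subset\mathbb P^1 .$$
It carries a family of elliptic curves with monodromy $g$. Line bundles on an annulus are trivial, so the family has a Weierstrass equation with holomorphic coefficients.

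Approximate the coefficients by Laurent polynomials on the closure of $\mathcal A=\{\delta<\operatorname{Re}w<\pi-\delta\}$, where $\pi-4\delta>2\chi$. The relatively minimal model is a projective elliptic surface $\Pi:X\to\mathbb P^1$ with a section. Over $\mathcal A$ it has smooth fibres and monodromy $g$.

**The metric.** Over $\mathcal A$, write the fibre coordinate as $z=b_1+b_2\tau(w)$, with $b_1,b_2\in\mathbb R/\mathbb Z$. The form
$$\varpi=db_1\wedge db_2=i\partial\bar\partial\big((\operatorname{Im}z)^2/\operatorname{Im}\tau\big)$$
is well defined on $\Pi^{-1}(\mathcal A)$. It is semipositive of rank one.

Let $\omega_X$ be a Kähler form with fibres of area one, invariant under the fibrewise involution $z\mapsto-z$. Since $g-1$ is invertible, $H^2(\Pi^{-1}\mathcal A,\mathbb R)$ is detected by integration over a fibre. So $\varpi-\omega_X=d\eta$ for an invariant real form $\eta$.

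The class of $\eta^{0,1}$ lies in $H^1(\Pi^{-1}\mathcal A,\mathcal O)=H^0(\mathcal A,R^1\Pi_*\mathcal O)$. The involution acts on this space by $-1$, so the class vanishes. Hence $\varpi=\omega_X+i\partial\bar\partial\varphi$ for some real $\varphi$.

Write $\xi=\operatorname{Re}w$. Let $\vartheta$ be a cutoff on $\mathcal A$ equal to $1$ for $2\delta\le\xi\le\pi-2\delta$. Let $\omega_1$ be an area form on $\mathbb P^1$ equal to $i\partial\bar\partial\xi^2$ on $\mathcal A$. The form $\omega_X+i\partial\bar\partial(\vartheta\varphi)$ is positive on the fibres over $\mathcal A$. So
$$\omega=\omega_X+i\partial\bar\partial(\vartheta\varphi)+K\Pi^*\omega_1$$
is Kähler for large $K$. Where $\vartheta=1$, it equals $\varpi+Ki\partial\bar\partial\xi^2$.

**The geodesic.** Choose $\sigma\in C_c^\infty(2\delta,\pi-2\delta)$ with $0\le\sigma\le2\chi$, $\sigma'>-1$, and $\sigma=2\chi$ on some interval. Define strictly convex functions $\psi_t$ by
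$$\psi_t\big(\xi+t\sigma(\xi)\big)=K\xi^2+2Kt\int_0^\xi y\,\sigma'(y)\,dy .$$
Along the line $t\mapsto\xi+t\sigma(\xi)$ we have $\psi_t'=2K\xi$ and $\dot\psi_t=-2K\int_0^\xi\sigma$. So $\psi$ solves the homogeneous real Monge–Ampère equation. It is the solution whose partial Legendre transform is affine in $t$, as in [Gu, GP2].

The function $u_t=\psi_t-K\xi^2$ is a constant multiple of $t$ near each end of the annulus. It therefore extends smoothly to $\mathbb P^1$. Pull it back to $X$. Where $\vartheta=1$, $\Omega$ is a sum of two semipositive forms of rank one; elsewhere $\Omega=\omega$. Thus $u$ is a smooth geodesic of maximal rank.

Its flow at $t=0$ is $w\mapsto w+is\sigma(\xi)$, with $b_1,b_2$ constant. Where $\sigma>0$, this is the suspension of the monodromy with return time $2\log\kappa_0/\sigma$. Its expansion rate is $\sigma/2$, and the shear between levels is linear in $s$. Hence $\lambda=\chi$. The levels where $\sigma=2\chi$ are Anosov levels of rate $\chi$.

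**Baire's theorem.** Let $\mathcal U$ be a nonempty open set with compact closure in the interior of the union of these levels. By Corollary 7, there is a neighbourhood $\mathcal N$ of the endpoints on which maximal rank holds and $\lambda<\pi/r_1$. We may also assume that all levels meeting $\mathcal U$ are Anosov levels of rate greater than $\pi/r_2$.

For a ball $\mathcal B\subset\mathcal U$ and $N\in\mathbb N$, consider the pairs in $\mathcal N$ with $\|u\|_{C^{r_2}(\mathcal B)}\le N$. This set is closed. It has empty interior by Proposition 8, since $\mathcal B$ always meets a closed orbit. Baire's theorem finishes the proof. ∎

### 7.2. Rough geodesics with small support

**Proposition 9.** *Let $n=2$, let $\omega$ be real-analytic, and let $O\subset X$ be open and nonempty. There is a nonempty compact set $K\subset O$, equal to the closure of its interior, with the following property.*

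*There are arbitrarily $C^\infty$-small $\phi_1$ such that the geodesic from $0$ to $\phi_1$ vanishes outside $K$ and is nowhere smooth in $(0,1)\times\operatorname{int}K$.*

*Proof.* **Step 1: an Anosov hypersurface.** By Givental [Gi], closed non-orientable surfaces whose Euler characteristic is negative and divisible by four have Lagrangian embeddings in $\mathbb R^4$. By scaling and Darboux's theorem, one of them embeds in $O$.

Give it a hyperbolic metric. By Weinstein's neighbourhood theorem, a small cosphere bundle embeds in $O$ with the geodesic flow as its characteristic flow. Approximate a defining function of this hypersurface by a real-analytic function $H$, defined near it. For small $\delta$, the Hamiltonian flow of $H$ is Anosov with dense closed orbits on every level in $K=\{|H|\le\delta\}$.

**Step 2: a smooth geodesic supported in $K$.** The geodesic equation can be written $\ddot U=g_U^{\alpha\bar\beta}\dot U_\alpha\dot U_{\bar\beta}$, where $g_U$ is the metric $\omega_U$. By the Cauchy–Kovalevskaya theorem, it has a solution $U(T,x)$ near $\{0\}\times K$ with $U(0,\cdot)=0$ and $\dot U(0,\cdot)=H$.

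Take a smooth even function that is positive on $(-\delta,\delta)$, zero elsewhere, and has nonzero derivative for $0<|\tau|<\delta$. Let $h$ be a small positive multiple of it. By the contraction principle, the equation $\tau=\dot U(th'(\tau),x)$ has a unique smooth solution $\tau(t,x)$. Put
$$T=th'(\tau),\qquad u(t,x)=U(T,x)-T\tau+th(\tau).$$
Differentiation gives
$$du=d_xU(T,x)+h(\tau)\,dt.$$
The function $u$ vanishes at $t=0$ and where $|H|\ge\delta$. Extend it by zero. It is $C^\infty$-small when $h$ is, so $\omega_{u_t}>0$.

Let $f$ be a local leaf of $U$, on which $\dot U$ has the constant value $\tau$. Along $\zeta\mapsto f(h'(\tau)\zeta)$, the formula for $du$ shows that $\dot u$ is constant and $\partial_z\psi$ is holomorphic. These curves are therefore tangent to $\ker\Omega$, and they pass through every point. So $u$ is a geodesic, with $\dot u_0=h(H)$.

Put $I=(0,h(0))$ and $\mathcal U=[0,1]\times\{0<|H|<\delta\}$. Since $\tau=H$ wherever $h'(\tau)=0$ or $h'(H)=0$, we have $\mathcal U=\{\dot u\in I\}$. All levels with energy in $I$ are Anosov levels. Fix a positive continuous function $\chi_0$ on $\mathcal U$ that is strictly less, at each point, than the expansion rate of the level through that point.

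**Step 3: admissible perturbations.** Call a geodesic of maximal rank starting at $0$ *admissible* if:

* it vanishes outside $K$;
* $\{\dot u\in I\}=\mathcal U$;
* the level through each point of $\mathcal U$ is an Anosov level whose rate exceeds $\chi_0$ at that point.

Suppose $u$ is admissible, and $b\ge0$ is supported in $\{\dot u_1\in I'\}$ for a compact interval $I'\subset I$. Choose a compact interval $I''\subset I$ containing $I'$ in its interior.

Both $\dot u$ and $\dot u^\epsilon$ are constant on their own leaves, and they are uniformly close for small $\epsilon$. So at a point where $\dot u\notin I''$, both leaves in (6.1) avoid $\operatorname{supp}b$, and $u^\epsilon=u$ there. Only a compact family of levels changes. Hence $u^\epsilon$ is admissible for small $\epsilon$.

**Step 4: iteration.** Take a countable basis of balls $\mathcal B$ with compact closure in $\mathcal U\cap\{0<t<1\}$. For each, fix a non-integer $r(\mathcal B)>\pi/\inf_{\mathcal B}\chi_0$. Enumerate the pairs $(\mathcal B,N)$ with $N\in\mathbb N$.

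Given an admissible geodesic and such a pair, Proposition 8 and Step 3 give an admissible geodesic, with arbitrarily close endpoint, that is not $C^{r(\mathcal B)}$ on $\mathcal B$. Indeed, either $u$ or $u^\epsilon$ will do.

Treat the pairs in turn. The failure of $\|u\|_{C^{r(\mathcal B)}(\mathcal B)}\le N$ is an open condition. We can therefore choose the later changes so small that the endpoints converge in $C^\infty$ and every earlier failure persists in the limit. The limiting geodesic has the required properties. ∎

### 7.3. Proof of Theorem C

**Part 2.** Real-analytic Kähler forms are dense in the class $[\omega]$. Indeed, Yau's theorem with a real-analytic volume form gives one such form, and potentials can be approximated by real-analytic functions. So we may assume that $\omega$ is real-analytic and $\phi=0$.

Run through a countable basis of open sets of $X$. Apply Proposition 9 in each one that is disjoint from the compact sets already chosen. This gives disjoint compact sets $K_i$ whose interiors have dense union, and geodesics $u^i$ supported in $K_i$. Choose their endpoints so that the sum converges in $C^\infty$ and is as small as we wish.

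The equation is local, so finite sums of the $u^i$ are geodesics. By the comparison principle, so is their uniform limit $u$. It has maximal rank by Theorem A(3). It equals $u^i$ on $K_i$, so it is nowhere smooth.

**Part 3.** Cut off the higher-order terms of a local potential and rescale. We may then assume that $\omega=i\partial\bar\partial(|z|^2+|w|^2)$ on a chart $\{|z|<3,\ |w|<3\}\subset\mathbb C^2\times\mathbb C^{n-2}$.

Let $\vartheta(w)$ be a cutoff supported in $|w|<2$ and equal to $1$ for $|w|\le1$. Let $\vartheta_1$ be a cutoff in the chart equal to $1$ on $\{|z|\le1,\ |w|\le2\}$. Fix $0<\epsilon_1\le1/4$ such that $-\epsilon_1\vartheta_1$ is $\omega$-plurisubharmonic.

Proposition 9, applied on a large flat torus, gives a geodesic $u^0(t,z)$ supported in $|z|<1$ and nowhere smooth on an open set. We may take its endpoint $b$ to satisfy $|b|\le\epsilon_1$. Let $u$ be the geodesic from $0$ to $b(z)\vartheta(w)$. It has maximal rank if $b$ is small enough.

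The function
$$\max\big\{u^0(t,z)-(|w|-\tfrac12)_+^2,\ -\epsilon_1\vartheta_1\big\}$$
vanishes near the boundary of the chart. Extended by zero, it is $\omega$-plurisubharmonic, because $|w|^2-(|w|-\frac12)_+^2$ is convex. It lies below the boundary data. Hence $u\ge u^0$ for $|z|<1$ and $|w|<\frac12$.

Conversely, let $f$ be a leaf of $u^0$ in $|z|<1$, and let $|w|<\frac12$. On $\zeta\mapsto(f(\zeta),w)$, the function $u-u^0$ is bounded, subharmonic and zero on $\partial S$. So $u\le u^0$ there. Thus $u=u^0$ on this region, which proves part 3.

**Part 1.** Let $n=1$, and let $\mathcal C$ be the set of critical values of $\dot u_0$. The leaf through a critical point is constant. On it, $p$ is holomorphic and independent of $s$, hence constant. So the point is critical for $\phi_1-\phi_0$, with the same critical value. By Sard's theorem, the compact set $\mathcal C$ has measure zero.

Let $I$ be an open interval whose closure avoids $\mathcal C$. On $\{\dot u_0\in I\}$, the differential $D\Psi_s$ preserves both $d\dot u_0$ and the nonvanishing Hamiltonian field. It is therefore unipotent and triangular in a continuous frame, so it grows at most linearly. Thus $\lambda_I=0$, and Theorem A(2) shows that $u$ is smooth on $\{\dot u\notin\mathcal C\}$.

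Finally, suppose $\dot u$ maps a connected open set into $\mathcal C$. Then $\dot u$ is constant on that set. The leaves through it are constant, so $u=\phi_0+t\dot u$ is smooth there. Hence $u$ is smooth on a dense open set. ∎
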